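\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Hh}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}

\title[Light-ray stability and Navier--Stokes--Maxwell]{Light-Ray Stability for Maxwell--Ohm Evolution and Well-Posedness of the 2D Navier--Stokes--Maxwell System in the Energy Space}
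\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yu proved that Maxwell--Ohm evolution in dimension $d=2,3$ is stable under weak convergence of the velocity in $L^2_tH^s_x$ for $s>d/2$, and that it can be unstable at $s=d/2$. We identify the stable critical sequences. For velocities converging weakly in $L^q_tH^{d/2}_x$ and currents measured in $L^p_tL^2_x$, where $1<p\le2$ and $p<q$, stability uniformly in the initial time is equivalent to a bound for the velocities along light rays.

In two dimensions we show that the Navier--Stokes equations enforce this bound. As a consequence, the incompressible Navier--Stokes--Maxwell system on $\R^2$ or $\T^2$ is globally well posed for arbitrary $L^2$ data. The solution is unique in the energy class, satisfies the energy identity, and depends continuously on the data.
\end{abstract}

\subjclass[2020]{Primary 35Q61, 35Q35; Secondary 35B35, 35D30, 42B37}
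\keywords{Maxwell--Ohm evolution, Navier--Stokes--Maxwell system, Leray solutions, weak-to-strong stability, light-ray transform}
\maketitle

\section{Introduction and main results}\label{sec:intro}

Ohm's law multiplies the velocity of a conducting fluid by a magnetic field which, at the level of the energy, is merely square integrable. This product is usually controlled by bounding the velocity in $L^\infty_x$, and the space $H^{d/2}$ just fails to give such a bound. Yu \cite{Yu} showed that the failure matters. Suppose that prescribed velocities on $\T^d$ converge weakly, are bounded in $L^2_tL^\infty_x$, and have uniformly small Fourier tails in that norm. Then strongly convergent data produce strongly convergent fields, weakly convergent currents, and convergent Lorentz forces \cite[Theorem~1.1]{Yu}. This covers weak convergence in $L^2_tH^s_x$ for $s>d/2$. At $s=d/2$ there are velocities and data tending to zero whose Lorentz forces converge to a nonzero measure on a light ray \cite[Theorem~1.2]{Yu}.

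In 2D the critical space $L^2_tH^1_x$ is the one given by viscous dissipation, so the same difficulty stands in the way of a Leray theory for the Navier--Stokes--Maxwell system. Masmoudi \cite{Mas} proved global well-posedness on $\R^2$ for electromagnetic data in $H^s$, $s>0$, and Ars\'enio--Gallagher \cite{AG} obtained bounds uniform in the speed of light. Small data with electromagnetic part in the logarithmic space $L^2_{\log}$ were treated in \cite{IK,GIM}, and a preprint of Miao--Zheng \cite{MZ} addresses large data in that space. Finite-energy solutions of a one-dimensional compressible model are constructed in \cite{Yu1D}. For general $L^2$ data in 2D, even existence is described as open in the recent papers \cite{HIS,SH}.

We show that at the critical index only the size of the velocity along light rays matters, and that a planar viscous fluid controls this size:
\[
\begin{array}{lcl}
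\text{prescribed velocity, } s=d/2 &:& \text{stability}\iff\text{bounded light-ray norms},\\[1mm]
\text{Navier--Stokes velocity, } d=2 &:& \text{global well-posedness in }L^2.
\end{array}
\]

Let $\Omega$ be $\R^d$ or $\T^d=(\R/2\pi\mathbb Z)^d$, with $d=2,3$. All vector fields take values in $\R^3$. When $d=2$ we put $\nabla=(\partial_1,\partial_2,0)$ and identify $\R^2$ with $\R^2\times\{0\}$; this includes the planar polarization used in \cite{Yu,AG}. The Maxwell--Ohm system with velocity $v$ and conductivity $\sigma>0$ is
\begin{equation}\label{eq:MO}
\partial_tE-\curl B=-j,\qquad \partial_tB+\curl E=0,\qquad j=\sigma(E+v\times B).
\end{equation}
Its energy space is $\Hh=\{X=(E,B)\in L^2(\Omega):\diver B=0\}$. A solution is required to satisfy $X\in C_t\Hh$ and $j\in L^1_tL^2_x$.

Fix $T>0$. For $1<p\le2$ the \emph{light-ray norm} of $v$ is
\begin{equation}\label{eq:ray}
\norm v_{\cR^p}=\sup\Bigl\|\Bigl(\sum_i\int_\Omega|v(t,x+t\omega_i)|^2\rho_i(x)\dd x\Bigr)^{1/2}\Bigr\|_{L^p(0,T)}.
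\end{equation}
The supremum runs over finite families of directions $\omega_i\in S^{d-1}$ and densities $\rho_i\ge0$ with $\sum_i\int\rho_i=1$. For $p=2$ this is simply
\[
\norm v_{\cR^2}^2=\sup_{\omega\in S^{d-1}}\operatorname*{ess\,sup}_{x\in\Omega}\int_0^T|v(t,x+t\omega)|^2\dd t .
\]
Both $T^{1/p-1/2}\norm v_{\cR^2}$ and $\norm v_{L^p_tL^\infty_x}$ dominate $\norm v_{\cR^p}$.

\begin{theorem}[Light-ray criterion at $s=d/2$]\label{thm:linear}
Let $d\in\{2,3\}$, $1<p\le2$, and $p<q<\infty$. Suppose that
\[
v_n\weak v\quad\text{in }L^q(0,T;H^{d/2}(\Omega))
\]
and that each $\norm{v_n}_{\cR^p}$ is finite. Then \eqref{eq:MO} with velocity $v_n$ is uniquely solvable from every initial time and every state in $\Hh$, and the following alternative holds.
\begin{enumerate}
\item[(i)] If $\sup_n\norm{v_n}_{\cR^p}<\infty$, then \eqref{eq:MO} is also uniquely solvable with velocity $v$. Whenever $X_n(0)\to X(0)$ in $\Hh$, the corresponding solutions satisfy
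\begin{equation}\label{eq:conv}
\begin{gathered}
X_n\to X\ \text{ in }C([0,T];\Hh),\qquad j_n\weak j\ \text{ in }L^p_tL^2_x,\\
j_n\times B_n\weak j\times B\ \text{ in }L^1_{t,x}.
\end{gathered}
\end{equation}
\item[(ii)] If $\sup_n\norm{v_n}_{\cR^p}=\infty$, then along a subsequence there are times $s_n\in[0,T)$ and solutions on $[s_n,T]$ with velocity $v_n$ such that
\[
X_n(s_n)\to0\ \text{ in }\Hh,\qquad \norm{j_n}_{L^p(s_n,T;L^2)}\to\infty .
\]
\end{enumerate}
\end{theorem}

The Navier--Stokes--Maxwell system with viscosity $\nu>0$ is
\begin{equation}\label{eq:NSM}
\begin{gathered}
\partial_tu-\nu\Delta u=\PP(j\times B-u\cdot\nabla u),\qquad \diver u=\diver B=0,\\
\partial_tE-\curl B=-j,\qquad\partial_tB+\curl E=0,\qquad j=\sigma(E+u\times B),
\end{gathered}
\end{equation}
where $\PP$ is the Leray projection. The speed of light has been set to one by rescaling time and the unknowns, which changes only $\nu$ and $\sigma$. A \emph{finite-energy solution} on $[0,T]$ is a distributional solution $U=(u,E,B)$ that is weakly continuous in $L^2$ and has $\nabla u,j\in L^2_{t,x}$. No energy inequality is assumed.

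\begin{theorem}[Well-posedness in the energy space]\label{thm:NSM}
Let $\Omega=\R^2$ or $\T^2$, and let $U_0=(u_0,E_0,B_0)\in L^2(\Omega)$ with $\diver u_0=\diver B_0=0$. For every $T>0$, system \eqref{eq:NSM} has exactly one finite-energy solution on $[0,T]$ with $U(0)=U_0$. It has the following properties.
\begin{enumerate}
\item[(i)] $U\in C([0,T];L^2)$, and for every $t\in[0,T]$,
\begin{equation}\label{eq:energy}
\frac12\norm{U(t)}_2^2+\int_0^t\Bigl(\nu\norm{\nabla u}_2^2+\frac1\sigma\norm j_2^2\Bigr)\dd r=\frac12\norm{U_0}_2^2 .
\end{equation}
\item[(ii)] $\norm u_{\cR^p}\le C(p,T,\nu,\sigma,\norm{U_0}_2)$ for $1<p<2$, and $j\times B\in L^2(\tau,T;H^{-1})$ for $0<\tau<T$.
\item[(iii)] If $U_{0,n}\to U_0$ in $L^2$, then $U_n\to U$ in $C([0,T];L^2)$ and $(\nabla u_n,j_n)\to(\nabla u,j)$ in $L^2_{t,x}$. In particular, $j_n\times B_n\to j\times B$ strongly in $L^2_tL^1_x$.
\end{enumerate}
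\end{theorem}

The case $q=2$ of Theorem~\ref{thm:linear} is the class in which \cite{Yu} finds instability. The velocities constructed there have size $1+2/(\sigma(t+e^{-n}))$ on one light ray, so they fall under (ii). It is essential that they travel at the speed of light. If $V_n$ is bounded in $H^{d/2}$ and $|w|\ne1$, the trace theorem on line segments shows that $V_n(x-tw)$ is bounded in $\cR^2$, even if every $V_n$ is unbounded. The spectral criterion of \cite{Yu} is contained in Proposition~\ref{prop:compact} below. Theorem~\ref{thm:NSM}(iii) shows that the planar Lorentz defect of \cite{Yu} cannot occur in the coupled system.

The proof of Theorem~\ref{thm:linear} treats $v$ as a smooth perturbation of the Maxwell group, in the spirit of Kato \cite{Kato}. This requires a weighted estimate for free waves in terms of ray integrals of the weight. Such estimates are of Mizohata--Takeuchi type, and Cairo \cite{Cairo} showed that the Mizohata--Takeuchi conjecture fails for general weights. Here the critical regularity of the weight is enough. We combine the angular decomposition of Seeger--Sogge--Stein \cite{SSS} with the localized Strichartz estimate of Klainerman--Tataru \cite{KT}.

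The main new step toward Theorem~\ref{thm:NSM} is the pointwise inequality of Proposition~\ref{prop:pointwise}. For every constant vector $\omega$, Ohm's law gives
\begin{equation}\label{eq:drag}
(u-\omega)\cdot(j\times B)=-\frac1\sigma|j|^2+j\cdot(E+\omega\times B).
\end{equation}
Thus the Lorentz force drags the fluid toward the velocity $\omega$, up to an error governed by $E+\omega\times B$. When $|\omega|=1$, this part of the field is controlled by the energy flux through the null planes $x\cdot\omega-t=\mathrm{const}$. Null fluxes are used in a related way by Glassey--Schaeffer \cite{GS} for the Vlasov--Maxwell system, and we estimate them with a weight like that of Alinhac \cite{Ali}. We insert \eqref{eq:drag} in a local energy identity with a backward heat kernel, as in partial regularity theory \cite{CKN}. To handle the pressure generated by $j\times B$, we give the local mean and the local variance of $u$ different weights.

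We know of no earlier proof of existence or uniqueness for \eqref{eq:NSM} with general $L^2$ data. Two natural statements remain unproved here. One is the endpoint $p=q$ of Theorem~\ref{thm:linear}(i). The other is existence for \eqref{eq:NSM} in 3D, where the dissipation is half a derivative below the critical index and our treatment of the pressure does not apply.

Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}. Section~\ref{sec:apriori} contains the a priori estimates for the coupled system, and Section~\ref{sec:wp} deduces Theorem~\ref{thm:NSM}.

\section{Light-ray weak-to-strong stability}\label{sec:linear}

We write $P_N$ for the Fourier projection onto $|\xi|\le N$. We also use smooth Littlewood--Paley cutoffs $S_l$, with symbols equal to one for $|\xi|\le2^l$ and to zero for $|\xi|\ge2^{l+1}$, and we put $\Delta_0=S_0$ and $\Delta_l=S_l-S_{l-1}$ for $l\ge1$. See \cite{BCD} for Bernstein's inequalities and the other standard estimates used below.

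A \emph{wave} on $I=[s,s']$ with \emph{source} $J\in L^1(I;L^2)$ is a solution $X\in C(I;\Hh)$ of
\[
\partial_tE-\curl B=-J,\qquad\partial_tB+\curl E=0 .
\]
We set $\norm X_W=\norm{X(s)}_2+\norm J_{L^1(I;L^2)}$. Waves with $J=0$ are called \emph{free}. They are defined for all times and denoted by $\Phi=(E_\Phi,B_\Phi)$, and $\norm\Phi$ is their conserved $L^2$ norm. If $\mathcal S(t)$ is the unitary Maxwell group, then
\begin{equation}\label{eq:duhamel}
X(t)=\mathcal S(t-s)X(s)-\int_I\mathbf 1_{r<t}\,\mathcal S(t-r)(J(r),0)\dd r .
\end{equation}
By Minkowski's inequality, weighted estimates for free waves therefore pass to all waves, with $\norm X_W$ in place of $\norm\Phi$.

A free wave is \emph{transverse} if $\diver E_\Phi=0$. Each of its components is then of the form $e^{it|D|}\phi_++e^{-it|D|}\phi_-$ with $\norm{\phi_\pm}_2\le\norm\Phi$. Since the gradient part of $E_\Phi$ is static, every free wave has the same magnetic field as a transverse one of no larger norm.

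For $v\in L^p_tL^2_x$ define the multiplier norm
\[
\norm v_{\cM^p}=\sup_{\norm\Phi\le1}\norm{v\times B_\Phi}_{L^p(0,T;L^2)} .
\]
It is convex and, by Fatou's lemma, lower semicontinuous. Hence it is weakly lower semicontinuous. Throughout this section $1<p\le2$.

\begin{lemma}[Energy solutions]\label{lem:solve}
Let $\norm v_{\cM^p}\le M$, and let $P$ be the identity or some $P_N$. Given $s\in[0,T)$, a state $X(s)\in\Hh$, and $G\in L^1(s,T;L^2)$, there is a unique wave on $[s,T]$ with source $Pj+G$, where $j=\sigma(E+v\times B)$. It satisfies
\begin{equation}\label{eq:solve}
\norm X_{C_tL^2_x}+\norm j_{L^p_tL^2_x}\le C(p,T,\sigma,M)\bigl(\norm{X(s)}_2+\norm G_{L^1_tL^2_x}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:duhamel}, every wave on $I\subset[0,T]$ obeys
\[
\norm{E+v\times B}_{L^p(I;L^2)}\le(T^{1/p}+M)\norm X_W .
\]
For a fixed initial state, the affine map $J\mapsto Pj+G$ on $L^1(I;L^2)$ thus has Lipschitz constant at most $\sigma(T^{1/p}+M)|I|^{1-1/p}$. Divide $[s,T]$ into intervals on which this is at most $1/2$ and solve successively.
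\end{proof}

\begin{proposition}[Compactness from a multiplier bound]\label{prop:compact}
Suppose that $v_n\weak v$ in $L^p_tL^2_x$ and
\begin{equation}\label{eq:compact-hyp}
\sup_n\norm{v_n}_{\cM^p}<\infty,\qquad\lim_{N\to\infty}\sup_n\norm{(I-P_N)v_n}_{L^1_tL^2_x}=0 .
\end{equation}
Let $P^n=I$ for all $n$, or $P^n=P_{N_n}$ with $N_n\to\infty$. Let $X_n$ be a wave with source $P^nj_n$, where $j_n=\sigma(E_n+v_n\times B_n)$, and let $X$ solve \eqref{eq:MO} with velocity $v$. If $X_n(0)\to X(0)$ in $\Hh$, then \eqref{eq:conv} holds.
\end{proposition}

\begin{proof}
By lower semicontinuity $\norm v_{\cM^p}<\infty$. Write $\mathcal O_n(E,B)=\sigma P^n(E+v_n\times B)$. The wave $X_n-X$ has source $\mathcal O_n(X_n-X)+G_n$, where
\[
G_n=P^nF_n+(P^n-I)j,\qquad F_n=\sigma(v_n-v)\times B .
\]

Fix $\eta>0$. We approximate $F_n$ in three steps, each of which costs $O(\eta)$ in $L^1_tL^2_x$ uniformly in $n$. First choose $N$ with $\norm{X-P_NX}_W\le\eta$, and use the multiplier bound to replace $B$ by $P_NB$. Next, as $P_NB$ is bounded, use the tail condition to replace $v_n-v$ by $P_{N'}(v_n-v)$ with $N'$ large. Finally, the operators
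\[
L(t)g=\sigma(P_{N'}g)\times P_NB(t)
\]
are Hilbert--Schmidt on $L^2$ and depend continuously on $t$. There is therefore a finite-rank orthogonal projection $\Pi$, with range consisting of functions of compact spectrum, such that $\sup_t\norm{(I-\Pi)L(t)}\le\eta$. Put $F_n'=\Pi L(t)(v_n-v)$. Since $P^nF_n'=F_n'$ for large $n$,
\[
\limsup_n\norm{G_n-F_n'}_{L^1_tL^2_x}\le C\eta .
\]

Now $F_n'=\sum_ic_{n,i}(t)g_i$ is a finite sum with $g_i\in H^2$ and $c_{n,i}\weak0$ in $L^p(0,T)$. Because $p>1$, the primitives of the $c_{n,i}$ tend to zero uniformly. By \eqref{eq:duhamel}, the wave $Y_n$ with source $F'_n$ and zero data tends to zero in $C_tH^2_x\subset C_tL^\infty_x$. Hence $\mathcal O_nY_n\to0$ in $L^1_tL^2_x$. Apply \eqref{eq:solve} to $X_n-X-Y_n$ with $G=\mathcal O_nY_n+G_n-F_n'$. This gives $\limsup_n\norm{X_n-X}_{C_tL^2_x}\le C\eta$, so the fields converge.

The currents are bounded in $L^p_tL^2_x$ by \eqref{eq:solve}. The remaining limits in \eqref{eq:conv} follow because each product has one weakly and one strongly convergent factor.
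\end{proof}

We next compare $\cM^p$ with $\cR^p$. Put
\[
[g]=\sup_{z\ne0}|z|^{-1/2}\norm{g(\cdot+z)-g}_{L^{2d}(\Omega)} .
\]
The embedding $H^{(d-1)/2}\subset L^{2d}$ gives $[g]\lesssim\norm g_{H^{d/2}}$. Also $\norm{\Delta_lg}_{2d}\lesssim2^{-l/2}[g]$ for $l\ge1$, since the kernel of $\Delta_l$ has mean zero.

\begin{lemma}[Weighted estimate for free waves]\label{lem:MT}
Let $p<q\le\infty$, and let $v(t)\in L^2+L^\infty$ for almost every $t$. Then
\begin{equation}\label{eq:MT}
\norm{v\,e^{\pm it|D|}\phi}_{L^p(0,T;L^2)}\le C(p,q,T)\Bigl(\norm v_{\cR^p}+\bigl\|[v(t)]\bigr\|_{L^q(0,T)}\Bigr)\norm\phi_2 .
\end{equation}
\end{lemma}

\begin{proof}
We may take $v$ scalar, the sign to be minus, and $\phi$ of compact spectrum. Functions on $\T^d$ are regarded as periodic functions, so that Fourier multipliers act through their Euclidean kernels. Put
\[
\phi_{20}=S_{20}\phi,\qquad\phi_k=\Delta_k\phi\ \ (k>20),\qquad \psi_k=e^{-it|D|}\phi_k,\qquad l_k=\lfloor k/2\rfloor .
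\]
Then
\begin{equation}\label{eq:split}
v\,e^{-it|D|}\phi=\sum_k(S_{l_k}v)\psi_k+\sum_k\sum_{l>l_k}(\Delta_lv)\psi_k .
\end{equation}

\emph{Step 1: low frequencies of $v$.} For $k>20$, decompose $\phi_k=\sum_\omega\phi_{k,\omega}$ smoothly into sectors of aperture $2^{-k/2}$ about directions $\omega$, and let $\psi_{k,\omega}=e^{-it|D|}\phi_{k,\omega}$. Each sector has length $O(2^k)$ along $\omega$ and width $O(2^{k/2})$. After it is rescaled to unit size, $|\xi|-\omega\cdot\xi$ is bounded with all its derivatives. Consequently
\begin{equation}\label{eq:packet}
|\psi_{k,\omega}(t,x+t\omega)|\le(\kappa_{k,\omega}*|\phi_{k,\omega}|)(x),\qquad0\le t\le T,
\end{equation}
with $\kappa_{k,\omega}\ge0$ independent of $t$ and $\norm{\kappa_{k,\omega}}_{L^1(\R^d)}\lesssim1$. We keep $\phi_{20}$ as one piece with an arbitrary direction. It also satisfies \eqref{eq:packet}, because the kernel of $e^{-it|D|}S_{21}$ is $O((1+|x|)^{-d-1})$.

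The spectra of the products $(S_{l_k}v)\psi_{k,\omega}$ have bounded overlap as $(k,\omega)$ varies. Let $\chi_k$ be the absolute value of the kernel of $S_{l_k}$, which we take to be even. Plancherel's theorem, \eqref{eq:packet}, and the Cauchy--Schwarz inequality give
\[
\Bigl\|\sum_k(S_{l_k}v)\psi_k(t)\Bigr\|_2^2\lesssim\sum_{k,\omega}\int|v(t,x+t\omega)|^2\rho_{k,\omega}(x)\dd x,
\]
where $\rho_{k,\omega}=\chi_k*\kappa_{k,\omega}*|\phi_{k,\omega}|^2$. As $\sum\norm{\rho_{k,\omega}}_1\lesssim\norm\phi_2^2$, the first sum in \eqref{eq:split} has $L^p_tL^2_x$ norm at most $C\norm v_{\cR^p}\norm\phi_2$.

\emph{Step 2: a localized Strichartz estimate.} Let $a=2d/(d-1)$, so that $\frac1{2d}+\frac1a=\frac12$. Fix $8<b<\infty$ with $\frac1b\le\frac1p-\frac1q$. Suppose that $g$ has spectrum in a cube of side $\mu$ meeting $\{\lambda/2\le|\xi|\le2\lambda\}$, where $1\le\mu\le2^{-10}\lambda$. Then
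\begin{equation}\label{eq:KT}
\norm{e^{-it|D|}g}_{L^b(0,T;L^a)}\lesssim\mu^{1/2}(\lambda/\mu^2)^{1/b}\norm g_2 .
\end{equation}
We recall the proof, following \cite{KT}. Let $\chi$ be a smooth cutoff adapted to the cube, and let $\xi_0$ be its center. In the variable $\eta=(\xi-\xi_0)/\mu$, the derivatives of $t|\xi|$ of order at least two are $O(|t|\mu^2/\lambda)$, and its Hessian on $\xi_0^\perp$ is definite and of that size. Stationary phase in these $d-1$ variables bounds the kernel of $\chi(D)^2e^{-it|D|}$ by
\[
C\mu^d(1+\mu^2|t|/\lambda)^{-(d-1)/2}.
\]
For $|t|\le T$ the periodized kernel satisfies the same bound, since the Euclidean kernel is $O(\mu^d(\mu|x|)^{-d-1})$ for $|x|\ge2T+1$. By interpolation with $L^2$, the $L^{a'}\to L^a$ norm is at most $C\mu(1+\mu^2|t|/\lambda)^{-(d-1)/(2d)}$. This function has $L^{b/2}_t$ norm $O(\mu(\lambda/\mu^2)^{2/b})$. Young's inequality and the $TT^*$ argument yield \eqref{eq:KT}.

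\emph{Step 3: high frequencies of $v$.} Fix $m\ge1$, and consider the terms of \eqref{eq:split} with $l=l_k+m\le k-10$. Split $\psi_k=\sum_Q\psi_{k,Q}$ along a partition of frequency space into cubes of side $2^l$. The spectra of $(\Delta_lv)\psi_{k,Q}$ have bounded overlap as $(k,Q)$ varies, uniformly in $m$. The $L^2_x$ norm of the sum of these terms is therefore at most
\[
C[v(t)]\Bigl(\sum_{k,Q}2^{-l_k-m}\norm{\psi_{k,Q}(t)}_a^2\Bigr)^{1/2}.
\]
By Minkowski's inequality and \eqref{eq:KT}, the last factor has $L^b_t$ norm $O(2^{-2m/b}\norm\phi_2)$. This is summable in $m$.

There remain the terms with $l>k-10$. Using \eqref{eq:KT} with $\mu=2^{k-10}$, or Bernstein's inequality if $k=20$, we have $\norm{\psi_k}_{L^b_tL^a_x}\lesssim2^{k/2-k/b}\norm\phi_2$. Moreover
\[
\sum_k\sum_{l>k-10}2^{-l/2}2^{k/2-k/b}<\infty .
\]
H\"older's inequality completes the proof.
\end{proof}

\begin{lemma}[Necessity of the ray bound]\label{lem:converse}
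If $v\in L^p_tL^2_x$, then $\norm v_{\cR^p}\le4\norm v_{\cM^p}$.
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to take $\rho_i=|a_i|^2$ in \eqref{eq:ray}, where $a_i\in L^2$ has compact spectrum. Choose an orthonormal basis $e_{i1},e_{i2}$ of $\omega_i^\perp\subset\R^3$. Choose $\xi_{i\alpha}=\xi_{i\alpha}^N\in\mathbb Z^d$ whose lengths and mutual distances tend to infinity with $N$, and such that $\xi_{i\alpha}/|\xi_{i\alpha}|\to\omega_i$. Set
\[
B^N=e^{-it|D|}\PP\sum_{i,\alpha}a_i\,e^{i\xi_{i\alpha}\cdot x}e_{i\alpha},\qquad E^N=-\frac D{|D|}\times B^N .
\]
This is a complex free wave whose norm tends to $2$. Expanding the symbols about $\xi_{i\alpha}$ gives, uniformly on $[0,T]\times\Omega$,
\[
B^N=\sum_{i,\alpha}a_i(x-t\omega_i)\,e^{i(\xi_{i\alpha}\cdot x-t|\xi_{i\alpha}|)}e_{i\alpha}+o(1).
\]
The cross terms in $\norm{v(t)\times B^N(t)}_2^2$ tend to zero by the Riemann--Lebesgue lemma. Since $\sum_\alpha|v\times e_{i\alpha}|^2\ge|v|^2$, for almost every $t$ we obtain
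\[
\lim_{N\to\infty}\norm{v(t)\times B^N(t)}_2^2\ge\sum_i\int|v(t,x+t\omega_i)|^2\rho_i(x)\dd x .
\]
Apply the multiplier bound to the real and imaginary parts, and use Fatou's lemma in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Lemmas~\ref{lem:MT} and~\ref{lem:converse} give
\[
\tfrac14\norm{v_n}_{\cR^p}\le\norm{v_n}_{\cM^p}\lesssim\norm{v_n}_{\cR^p}+\norm{v_n}_{L^q_tH^{d/2}_x}.
\]
Unique solvability follows from Lemma~\ref{lem:solve}. In case (i), both conditions in \eqref{eq:compact-hyp} hold, and Proposition~\ref{prop:compact} applies.

For (ii), let $C_n$ be the least constant such that $\norm j_{L^p(s,T;L^2)}\le C_n\norm{X(s)}_2$ for all $s$ and all solutions with velocity $v_n$. It suffices to show that $C_n$ is unbounded, since almost extremal solutions can then be normalized by $\norm{X_n(s_n)}_2=C_n^{-1/2}$. By superposition, the solution in Lemma~\ref{lem:solve} with $P$ the identity satisfies, on any interval $I=[s,s']$,
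\[
\norm j_{L^p(I;L^2)}\le C_n\bigl(\norm{X(s)}_2+\norm G_{L^1(I;L^2)}\bigr).
\]
A free wave $\Phi$ is such a solution, with $j=\sigma(E_\Phi+v_n\times B_\Phi)$ and $G=-j$. Hence $\norm j_{L^p(I;L^2)}\le2C_n\norm\Phi$ whenever $C_n|I|^{1-1/p}\le1/2$. If $C_n$ were bounded, summing over such intervals would bound $\norm{v_n}_{\cM^p}$, and therefore $\norm{v_n}_{\cR^p}$.
\end{proof}

\begin{remark}[The spectral criterion]
Since $\norm v_{\cM^2}\le\norm v_{L^2_tL^\infty_x}$, Proposition~\ref{prop:compact} with $p=2$ contains \cite[Theorem~1.1]{Yu}. It shows that the Fourier tails need only be small in $L^1_tL^2_x$, rather than in $L^2_tL^\infty_x$. Neither that proposition nor Lemma~\ref{lem:solve} uses the constraint $\diver B=0$.
\end{remark}

\section{The light-ray bound for the coupled system in 2D}\label{sec:apriori}

From now on $d=2$. On $\T^2$, $|x|$ denotes the distance to the origin. Convolutions are taken over $\Omega$.

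\subsection{The truncated system and its kernels}

Consider \eqref{eq:NSM} with initial datum $P_nU_0$ and with Amp\`ere's law replaced by
\begin{equation}\label{eq:trunc}
\partial_tE-\curl B=-P_nj .
\end{equation}
Ohm's law and the momentum equation are unchanged. A contraction argument gives a local solution in $H^m\times P_n\Hh$ for every $m\ge2$. Since $E=P_nE$, it satisfies the energy identity \eqref{eq:energy} with datum $P_nU_0$. Bernstein's inequality then gives $\norm{j\times B}_{H^m}\le C_{m,n}(1+\norm u_{H^m})$, and the usual estimates for the 2D Navier--Stokes equations show that the solution is global and smooth.

In this section $(u,E,B)$ denotes this solution and $f=j\times B$. Implicit constants depend on $T,\nu,\sigma$ and an upper bound for $\norm{U_0}_2$, but not on $n$. The energy identity gives
\begin{equation}\label{eq:bounds}
\norm u_{L^\infty_tL^2_x}+\norm u_{L^2_tH^1_x}+\norm j_{L^2_{t,x}}+\norm{(E,B)}_W\lesssim1 .
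\end{equation}

Let $H_s$ be the kernel of $e^{\nu s\Delta}$, and define
\[
K_s(x)=1+\frac{|x|^2}{(s+|x|^2)^2},
\]
\[
\sH g(t)=\int_0^tH_{t-r}*g(r)\dd r,\qquad\sK g(t)=\int_0^tK_{t-r}*g(r)\dd r .
\]
For $0<s\le T$ and a suitable $c>0$,
\begin{equation}\label{eq:heat}
H_s+(\sqrt s+|x|)|\nabla H_s|\lesssim\gamma_s:=\frac1se^{-c|x|^2/s},\qquad H_s+K_s\gtrsim\frac1{s+|x|^2}.
\end{equation}
The second bound holds because $H_s\gtrsim1/s$ for $|x|\le2\sqrt s$.

The kernel of $e^{\nu s\Delta}\PP$ has the form
\begin{equation}\label{eq:oseen}
AH_s+Z_s,\qquad A=\operatorname{diag}(\tfrac12,\tfrac12,1),\qquad|Z_s|\lesssim K_s .
\end{equation}
Indeed, on $\R^2$ put $\theta=|x|^2/(4\nu s)$. Then $\nabla\Delta^{-1}H_s=(1-e^{-\theta})x/(2\pi|x|^2)$, so
\[
\nabla^2\Delta^{-1}H_s=\frac12H_sI_2+\frac1{8\pi\nu s}\Bigl(\frac{1-e^{-\theta}}\theta-e^{-\theta}\Bigr)\Bigl(I_2-\frac{2x\otimes x}{|x|^2}\Bigr).
\]
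The first bracket is $O(\theta/(1+\theta)^2)$, and $\PP$ does not affect the third component. This proves \eqref{eq:oseen} on $\R^2$. Fix a smooth cutoff $0\le\zeta\le1$, supported in $|x|<2$ and equal to one for $|x|\le1$. The Green function of $\T^2$ is $\frac1{2\pi}\zeta\log|x|$ plus a smooth function. On the fundamental square, the periodic kernels therefore differ from the Euclidean ones by functions bounded uniformly in $s\le T$, and \eqref{eq:oseen} holds there too. On both domains the kernel of $\nabla\Delta^{-1}$ is $O(1/|x|)$.

\subsection{Two consequences of the local energy law}

Every wave satisfies
\begin{equation}\label{eq:poynting}
\partial_te+\diver(E\times B)=-J\cdot E,\qquad e=\tfrac12|X|^2 .
\end{equation}
In particular, the energy of a free wave in a set at time $r$ is at most its energy at time $t$ in the $|t-r|$-neighborhood of that set.

\begin{lemma}[The remainder kernel]\label{lem:K}
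Every wave $X$ on $[0,T]$ satisfies
\[
\sup_{t\in[0,T],\ x\in\Omega}\ \int_0^T\!\!\int K_{|t-r|}(x-y)|X(r,y)|^2\dd y\dd r\le C_T\norm X_W^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:duhamel} we may assume that $X$ is free. The constant term of $K$ and the region $|x-y|>1$ contribute $O(\norm X^2)$. On the annulus $2^{-l-1}<|x-y|\le2^{-l}$, $l\ge0$, we have
\[
K_s-1\lesssim\min(4^l,4^{-l}s^{-2}).
\]
The integral of the right side is $O(1)$ over $s>0$, and $O(2^{-l})$ over $s>2^{-l-2}$. For $|t-r|\le2^{-l-2}$ we use finite speed of propagation. The annulus thus contributes at most
\[
C\int_{2^{-l-2}<|x-y|<2^{-l+1}}|X(t,y)|^2\dd y+C2^{-l}\norm X^2 .
\]
The enlarged annuli have bounded overlap, so we may sum over $l$.
\end{proof}

\begin{lemma}[The null-flux potential]\label{lem:flux}
Let $X=(E,B)$ be a wave on $[0,T]$ with $\norm X_W\lesssim1$, and set
\[
\varrho_\omega=|E+\omega\times B|^2,\qquad V=\inf_{\omega\in S^1}\sH\varrho_\omega .
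\]
Then $\int_0^T\!\int V|\Phi|^2\dd x\dd t\lesssim\norm\Phi^2$ for every transverse free wave $\Phi$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:MT} with $p=2$ and $q=\infty$ to $v=\sqrt{1+V}$. Since $\varrho_\omega\le2|X|^2$, we have $V(t)\in L^1$, so $v(t)\in L^2+L^\infty$. For the same reason,
\[
|V(t,x+z)-V(t,x)|\le2\int_0^t\bigl(|H_s(\cdot+z)-H_s|*|X(t-s)|^2\bigr)(x)\dd s .
\]
The $L^4_x$ norm of the right side is at most
\[
C\int_0^\infty s^{-3/4}\min(1,|z|s^{-1/2})\dd s=C'|z|^{1/2}.
\]
Hence $[v(t)]\le[V(t)]\lesssim1$.

It remains to bound $\norm v_{\cR^2}$. Fix $x$ and $\omega$. On the ray $x+t\omega$ we use $V\le\sH\varrho_\omega$ with this same $\omega$. As $|z|^2\le2|z+s\omega|^2+2s^2$, \eqref{eq:heat} gives $\int_0^TH_s(z+s\omega)\dd s\lesssim1+\log^+(1/|z|)$. Therefore
\begin{equation}\label{eq:rayV}
\int_0^TV(t,x+t\omega)\dd t\lesssim1+\int_0^T\!\!\int\log^+\frac1{|y-x-r\omega|}\,\varrho_\omega(r,y)\dd y\dd r .
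\end{equation}
Let $g_L(\tau)=\min(L,\log^+(1/|\tau|))$ and $m(z)=\zeta(z)\int_{-\infty}^{\omega\cdot z}g_L$. This is a Lipschitz function on $\Omega$. Uniformly in $L$,
\[
m=O(1),\qquad\nabla m=\zeta(z)g_L(\omega\cdot z)\,\omega+O(1).
\]
With $m$ evaluated at $z=y-x-r\omega$, \eqref{eq:poynting} gives
\[
\frac{\mathrm d}{\mathrm dr}\int me\dd y=\int\nabla m\cdot(E\times B-e\omega)\dd y-\int mJ\cdot E\dd y .
\]
Integrating in time, we obtain
\[
\int_0^T\!\!\int\zeta(z)g_L(\omega\cdot z)\bigl(e-\omega\cdot(E\times B)\bigr)\dd y\dd r\lesssim1 .
\]
Finally,
\[
\varrho_\omega=|E|^2+|\omega\times B|^2-2\omega\cdot(E\times B)\le2\bigl(e-\omega\cdot(E\times B)\bigr),
\]
and $|\omega\cdot z|\le|z|$. Letting $L\to\infty$ bounds the right side of \eqref{eq:rayV}.
\end{proof}

\subsection{A pointwise bound for the velocity}

\begin{proposition}[Pointwise inequality]\label{prop:pointwise}
There is a function $\Theta\ge0$ with $\norm\Theta_{L^1(0,T)}\lesssim1$ such that, on $(0,T]\times\Omega$,
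\begin{equation}\label{eq:pointwise}
|u|^2+\sH|j|^2\lesssim\inf_{\omega\in S^1}\sH|E+\omega\times B|^2+\sK|j|^2+\Theta(t)+\frac1t .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\omega\in S^1$ and a point $(t_0,x_0)$. By translation we take $x_0=0$. For $0\le t<t_0$ put
\[
s=t_0-t,\qquad h=H_s,\qquad\bar u(t)=\int hu\dd x,\qquad w=u-\bar u .
\]
Then $\partial_th=-\nu\Delta h$, $\int hw=0$, and $\diver w=0$. We study
\[
\cF(t)=\frac12A^{-1}(\bar u-\omega)\cdot(\bar u-\omega)+\frac12\int h|w|^2\dd x .
\]
This function is bounded because $u$ is smooth, and
\begin{equation}\label{eq:ends}
\cF(0)\lesssim1+\int H_{t_0}|u(0)|^2\lesssim\frac1{t_0},\qquad\lim_{t\uparrow t_0}\cF(t)\ge\frac12|u(t_0,0)-\omega|^2 .
\end{equation}

\emph{Step 1: the derivative of $\cF$.} By \eqref{eq:oseen},
\[
\bar u'=\int h\,\PP(f-u\cdot\nabla u)=A\int hf+R,\qquad R=\int Z_sf-\int h\,\PP(u\cdot\nabla u).
\]
Let $\QQ=I-\PP=\nabla\Delta^{-1}\diver$. Write $\PP(u\cdot\nabla u)=u\cdot\nabla u+\nabla\mathsf p$, where $\mathsf p=(-\Delta)^{-1}\diver\diver(u\otimes u)$. Integration by parts gives
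\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\int h|w|^2+\nu\int h|\nabla u|^2=\int hw\cdot f-\int\QQ(hw)\cdot f+N,
\]
where
\[
N=\int\Bigl(\frac12|w|^2u+\mathsf p\,w\Bigr)\cdot\nabla h .
\]
Because of the factor $A^{-1}$ in $\cF$, the two main force terms add up to $\int h(u-\omega)\cdot f$. By \eqref{eq:drag} and Young's inequality,
\begin{equation}\label{eq:dF}
\cF'+\frac1{2\sigma}\int h|j|^2\le\frac\sigma2\int h\varrho_\omega+C\cF^{1/2}|R|+\Bigl|\int\QQ(hw)\cdot f\Bigr|+|N| .
\end{equation}
We estimate the last three terms. Put $\alpha(t)=\norm{u(t)}_{H^1}$. The functions $\Theta_1,\Theta_2,\Theta_3$ introduced below do not depend on $x_0$ or $\omega$.

\emph{Step 2: the term $R$.} We have $\norm h_4\lesssim s^{-3/4}$ and $\norm{u\cdot\nabla u}_{4/3}\le\norm u_4\norm{\nabla u}_2\lesssim\alpha^{3/2}$. Lemma~\ref{lem:K} gives $\sK|B|^2\lesssim1$. By the Cauchy--Schwarz inequality and the boundedness of $\PP$ on $L^{4/3}$,
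\begin{equation}\label{eq:R}
\Bigl(\int_0^{t_0}|R|\dd t\Bigr)^2\lesssim\sK|j|^2(t_0,0)+\Theta_1(t_0),\qquad\Theta_1(t_0)=\Bigl(\int_0^{t_0}\frac{\alpha(t)^{3/2}\dd t}{(t_0-t)^{3/4}}\Bigr)^2 .
\end{equation}
Fractional integration of order $1/4$ maps $L^{4/3}$ to $L^2$, by the Hardy--Littlewood--Sobolev inequality. Since $\alpha^{3/2}$ is bounded in $L^{4/3}$, we get $\norm{\Theta_1}_1\lesssim1$.

\emph{Step 3: the pressure generated by $f$.} Define
\[
\beta(t,s)=\sum_{l\ge0}\min\bigl(2^l\sqrt s,(2^l\sqrt s)^{-1/2}\bigr)\,2^l\norm{\Delta_lu(t)}_2 .
\]
The minimum has bounded sum in $l$ and bounded integral against $\mathrm ds/s$. Hence the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:beta}
\int_0^\infty\beta(t,s)^2\frac{\mathrm ds}s\lesssim\alpha(t)^2 .
\end{equation}
The norm of $\Delta_lu-\int h\Delta_lu$ in $L^4(\gamma_s\dd x)$ is bounded both by $C\sqrt s\norm{\nabla\Delta_lu}_\infty$ and by $Cs^{-1/4}\norm{\Delta_lu}_4$. By Bernstein's inequality,
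\[
\Bigl(\int\gamma_s|w|^4\Bigr)^{1/4}\lesssim\beta(t,s).
\]
Now $\QQ(hw)=\nabla\Delta^{-1}(w\cdot\nabla h)$. Using $\sqrt s+|x|\le|x-y|+(\sqrt s+|y|)$ and \eqref{eq:heat}, we find
\[
(\sqrt s+|x|)\,|\QQ(hw)(x)|\lesssim\frac1{\sqrt s}\int\gamma_s|w|\dd y+\int\frac{\gamma_s(y)|w(y)|}{|x-y|}\dd y\lesssim\frac{\beta(t,s)}{\sqrt s}.
\]
The last step is H\"older's inequality, with $\int\gamma_s(y)|x-y|^{-4/3}\dd y\lesssim s^{-2/3}$. Since $\norm B_2\lesssim1$, the second bound in \eqref{eq:heat} yields
\begin{equation}\label{eq:Q}
\begin{aligned}
\Bigl|\int\QQ(hw)\cdot f\Bigr|&\le C\frac{\beta(t,s)}{\sqrt s}\Bigl(\int\frac{|j|^2\dd x}{s+|x|^2}\Bigr)^{1/2}\\
&\le\frac1{4\sigma}\int(h+K_s)|j|^2+C\frac{\beta(t,s)^2}s .
\end{aligned}
\end{equation}
Put $\Theta_2(t_0)=\int_0^{t_0}\beta(t,t_0-t)^2(t_0-t)^{-1}\dd t$. By Fubini's theorem and \eqref{eq:beta}, $\norm{\Theta_2}_1\lesssim1$.

\emph{Step 4: convection.} We have $|\bar u|^3\le\int h|u|^3$. For $1\le r<\infty$, the Calder\'on--Zygmund and Gagliardo--Nirenberg inequalities therefore give
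\[
|N|\lesssim s^{-1/2}\int\gamma_s\bigl(|u|^3+|\mathsf p|^{3/2}\bigr)\lesssim s^{-\frac12-\frac1r}\norm u_{3r}^3\lesssim s^{-\frac12-\frac1r}\alpha^{3-\frac2r}.
\]
Taking $r=1$ and $r=4$, we obtain $\int_0^{t_0}|N|\dd t\lesssim\Theta_3(t_0)$, where
\[
\Theta_3(t_0)=\int_0^{t_0}\min\Bigl(\frac{\alpha(t)}{(t_0-t)^{3/2}},\frac{\alpha(t)^{5/2}}{(t_0-t)^{3/4}}\Bigr)\dd t .
\]
Splitting at $s=\alpha^{-2}$ shows that $\int_0^\infty\min(\alpha s^{-3/2},\alpha^{5/2}s^{-3/4})\dd s=6\alpha^2$. Hence $\norm{\Theta_3}_1\lesssim1$.

\emph{Step 5: conclusion.} Insert \eqref{eq:Q} in \eqref{eq:dF}, absorb the term $\frac1{4\sigma}\int h|j|^2$, and integrate in time. Use
\[
C\int_0^{t_0}\cF^{1/2}|R|\dd t\le\frac14\sup\cF+C^2\Bigl(\int_0^{t_0}|R|\dd t\Bigr)^2
\]
together with \eqref{eq:R}. With $\Theta=\Theta_1+\Theta_2+\Theta_3$, this gives
\[
\sup_{t<t_0}\cF+\sH|j|^2(t_0,0)\lesssim\cF(0)+\sH\varrho_\omega(t_0,0)+\sK|j|^2(t_0,0)+\Theta(t_0).
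\]
Now apply \eqref{eq:ends} and take the infimum over $\omega$.
\end{proof}

\subsection{Multiplier bounds for the velocity and the current}

Put $\ell(\tau)=(1+\log(T/\tau))^{1/2}$, and note that $\ell\in L^2(0,T)$.

\begin{proposition}[A priori multiplier bounds]\label{prop:mult}
For $0<\tau<T$ and every free wave $\Phi$,
\begin{equation}\label{eq:mult}
\norm{u\times B_\Phi}_{L^2(\tau,T;L^2)}+\bigl\||j|\,|B_\Phi|\bigr\|_{L^2(\tau,T;H^{-1})}\lesssim\ell(\tau)\norm\Phi .
\end{equation}
In particular, $\norm u_{\cM^p}\le C_p$ for $1<p<2$.
\end{proposition}

\begin{proof}
We may assume that $\Phi$ is transverse. Apply Proposition~\ref{prop:pointwise} on $[0,T+1]$, multiply by $|\Phi|^2$, and integrate. The first term on the right is controlled by Lemma~\ref{lem:flux}. The second is controlled by Fubini's theorem and Lemma~\ref{lem:K} applied to $\Phi$. Thus
\begin{equation}\label{eq:kato}
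\int_\tau^{T+1}\!\!\int\bigl(|u|^2+\sH|j|^2\bigr)|\Phi|^2\dd x\dd t\lesssim\ell(\tau)^2\norm\Phi^2 .
\end{equation}
This bounds the first term in \eqref{eq:mult}.

Let $\Gamma$ be the kernel of $(1-\Delta)^{-1}$. It satisfies
\[
0\le\Gamma(x)\lesssim1+\log^+\frac1{|x|}=1+\frac12\int_0^1\mathbf 1_{|x|<\sqrt s}\,\frac{\mathrm ds}s .
\]
We have $\norm g_{H^{-1}}^2=\iint\Gamma(x-y)g(x)g(y)\dd x\dd y$. For $g=|j||B_\Phi|$,
\[
2g(x)g(y)\le|j(x)|^2|\Phi(y)|^2+|j(y)|^2|\Phi(x)|^2,
\]
and so $\norm g_{H^{-1}}^2\le\int|j|^2\,(\Gamma*|\Phi|^2)$. By finite speed of propagation, for $s\le1$,
\[
\int_{|x-y|<\sqrt s}|\Phi(t,y)|^2\dd y\le\int_{|x-y|<2\sqrt s}|\Phi(t+s,y)|^2\dd y\lesssim s\,\bigl(H_s*|\Phi(t+s)|^2\bigr)(x).
\]
Therefore $\Gamma*|\Phi(t)|^2\lesssim\norm\Phi^2+\int_0^1H_s*|\Phi(t+s)|^2\dd s$. Fubini's theorem gives
\[
\int_\tau^T\norm g_{H^{-1}}^2\dd t\lesssim\norm\Phi^2+\int_\tau^{T+1}\!\!\int(\sH|j|^2)\,|\Phi|^2\dd x\dd t,
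\]
and \eqref{eq:kato} completes the proof of \eqref{eq:mult}.

Finally, H\"older's inequality on the intervals $(2^{-k-1}T,2^{-k}T)$ gives
\[
\norm u_{\cM^p}\lesssim\sum_{k\ge0}2^{-k(1/p-1/2)}(1+k)^{1/2}<\infty .\qedhere
\]
\end{proof}

\section{Well-posedness in the energy space in 2D}\label{sec:wp}

\subsection{Existence}

\begin{proposition}[Existence]\label{prop:exist}
For every $U_0$ as in Theorem~\ref{thm:NSM}, there is a finite-energy solution with $U(0)=U_0$ that satisfies \eqref{eq:bounds} and \eqref{eq:mult}.
\end{proposition}

\begin{proof}
Let $U_n=(u_n,X_n)$ solve the truncated system. By \eqref{eq:bounds}, $\partial_tu_n$ is bounded in $L^2_tH^{-2}_x$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, a subsequence of $u_n$ converges to some $u$ weakly in $L^2_tH^1_x$, strongly in $L^2_tL^2_{\rm loc}$, and weakly in $L^2_x$ uniformly in $t$.

Proposition~\ref{prop:mult} and the $H^1$ bound verify \eqref{eq:compact-hyp} with $p=3/2$. Let $X$ solve \eqref{eq:MO} with velocity $u$ and datum $(E_0,B_0)$. Proposition~\ref{prop:compact} gives $X_n\to X$ in $C([0,T];\Hh)$, together with $j_n\weak j$ and $j_n\times B_n\weak j\times B$. By \eqref{eq:bounds}, the currents converge weakly in $L^2_{t,x}$. Thus $(u,X)$ is a finite-energy solution.

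For fixed $\Phi$, the two terms in \eqref{eq:mult} are convex functionals of $u$ and of $j$. For the second term this uses $\Gamma\ge0$, which makes the $H^{-1}$ norm monotone on nonnegative functions. Both are lower semicontinuous on $L^2_{t,x}$ by Fatou's lemma, hence weakly lower semicontinuous. So \eqref{eq:mult} passes to the limit.
\end{proof}

Let $U$ be this solution, and let $\widetilde X$ be any wave on $I=[t_1,t_2]\subset[0,T]$ with source $\widetilde J$. From \eqref{eq:duhamel} and \eqref{eq:mult} we obtain
\begin{equation}\label{eq:transfer}
\norm{u\times\widetilde B}_{L^2(I;L^2)}+\bigl\||j|\,|\widetilde B|\bigr\|_{L^2(I;H^{-1})}\lesssim\ell(t_1)\norm{\widetilde X(t_1)}_2+\int_I\ell(r)\norm{\widetilde J(r)}_2\dd r .
\end{equation}
If $\widetilde X(t_1)=0$, the first term on the right is absent and $t_1=0$ is allowed.

\subsection{The energy inequality}

Write $g^\eps$ for the spatial convolution of $g$ with a standard even nonnegative mollifier, and $g^{\eps\eps}=(g^\eps)^\eps$. We shall use the following fact twice. If $g$ is locally integrable and $g(t,x)\times B(t,x+a)$ is bounded in $L^2_{t,x}$ uniformly in $a$, then
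\begin{equation}\label{eq:mollify}
g^{\eps\eps}\times B\weak g\times B\quad\text{in }L^2_{t,x}.
\end{equation}
Indeed, the left side is bounded by Minkowski's inequality and converges almost everywhere.

The next proof uses a truncation in the manner of Brezis--Browder \cite{BB}.

\begin{lemma}[Automatic energy inequality]\label{lem:ineq}
Every finite-energy solution satisfies \eqref{eq:energy} with $\le$ in place of equality, for every $t$.
\end{lemma}

\begin{proof}
The field $X$ is a wave with source $j$, so
\[
\frac12\norm{X(t)}_2^2-\frac12\norm{X(0)}_2^2=-\iint j\cdot E=-\frac1\sigma\iint|j|^2-\iint f\cdot u .
\]
Here $f=j\times B\in L^2_tL^1_x$, the integrals are over $(0,t)\times\Omega$, and $f\cdot u=-j\cdot(u\times B)$ is integrable by Ohm's law. Mollifying the momentum equation and using $u\in L^4_{t,x}$ gives
\[
\frac12\norm{u(t)}_2^2+\nu\iint|\nabla u|^2=\frac12\norm{u_0}_2^2+\lim_{\eps\to0}\iint f\cdot u^{\eps\eps}.
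\]
It suffices to show that this limit is at most $\iint f\cdot u$.

By Duhamel's formula and \eqref{eq:oseen}, $u=y+z+Ag$, where
\[
g=\sH f,\qquad z(t)=\int_0^tZ_{t-r}*f(r)\dd r,\qquad y=e^{\nu t\Delta}u_0-\sH\,\PP(u\cdot\nabla u).
\]
We have $y\in L^2_tL^\infty_x$. For its first term this is the embedding $L^2\subset B^{-1}_{\infty,2}$, and for its second it is the estimate of $\Theta_1$ after \eqref{eq:R}. By Lemma~\ref{lem:K}, $|z|^2\le C\sK|j|^2$. A second application of that lemma bounds $\iint|z|^2|B(\cdot+a)|^2$ uniformly in $a$. Hence $f\cdot(y+z)$ is integrable, and \eqref{eq:mollify} gives
\[
\iint f\cdot(y+z)^{\eps\eps}\longrightarrow\iint f\cdot(y+z).
\]
In particular, $f\cdot Ag=f\cdot u-f\cdot(y+z)$ is integrable.

The function $g\in C_tL^1_x\cap L^1_tW^{1,1}_x$ solves $\partial_tg-\nu\Delta g=f$ with $g(0)=0$. Put
\[
\mathcal E(g)=\frac12\int Ag(t)\cdot g(t)+\nu\iint\sum_iA\partial_ig\cdot\partial_ig,\qquad\Psi_L(\xi)=L\sqrt{L^2+A\xi\cdot\xi}-L^2 .
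\]
The function $\Psi_L$ is nonnegative and convex. Its gradient $(1+A\xi\cdot\xi/L^2)^{-1/2}A\xi$ is bounded. Testing the equation for $g^\eps$ with $\nabla\Psi_L(g^\eps)$ gives
\[
\int\Psi_L(g^\eps(t))+\nu\iint\sum_i\nabla^2\Psi_L(g^\eps)\,\partial_ig^\eps\cdot\partial_ig^\eps=\iint f^\eps\cdot\nabla\Psi_L(g^\eps).
\]
Let $\eps\to0$ and then $L\to\infty$. On the left we use Fatou's lemma. On the right we use $f^\eps\to f$ in $L^1$ and dominated convergence, noting that $|f\cdot\nabla\Psi_L(g)|\le|f\cdot Ag|$. The result is $\mathcal E(g)\le\iint f\cdot Ag$. Therefore
\[
\iint f\cdot Ag^{\eps\eps}=\mathcal E(g^\eps)\le\mathcal E(g)\le\iint f\cdot Ag,
\]
which completes the proof.
\end{proof}

\subsection{Uniqueness and continuous dependence}

\begin{proof}[Proof of Theorem~\ref{thm:NSM}]
Let $U$ be the solution from Proposition~\ref{prop:exist}. Part (ii) follows from \eqref{eq:mult}, the dyadic summation in Proposition~\ref{prop:mult}, Lemma~\ref{lem:converse}, and \eqref{eq:transfer} with $\widetilde X=X$ and $t_1=\tau$.

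Let $U'$ be any finite-energy solution with the same datum. Write $\delta u=u'-u$, and define $\delta B$, $\delta j$, $\delta U$ likewise.

\emph{Step 1: the cross identity.} For $0<\tau<t\le T$ we claim that
\begin{equation}\label{eq:cross}
\begin{aligned}
&\langle U,U'\rangle(t)-\langle U,U'\rangle(\tau)+2\int_\tau^t\!\!\int\Bigl(\nu\nabla u:\nabla u'+\frac1\sigma j\cdot j'\Bigr)\\
&\qquad=\int_\tau^t\!\!\int\Bigl((\delta u\cdot\nabla u)\cdot\delta u+j\cdot(\delta u\times\delta B)-\delta j\cdot(u\times\delta B)\Bigr).
\end{aligned}
\end{equation}
Differentiate $\langle U^\eps,U'^{\,\eps}\rangle$ and let $\eps\to0$. The viscous, convective, and Maxwell terms converge because $\nabla u$, $u\otimes u$, $j$, $E$ and their primed versions lie in $L^2_{t,x}$.

Two force terms remain. By \eqref{eq:transfer}, $|j||B|\in L^2(\tau,T;H^{-1})$, while $|u'^{\,\eps\eps}-u'|\to0$ in $L^2_tH^1_x$. Hence
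\[
\iint(j\times B)\cdot u'^{\,\eps\eps}\longrightarrow-\iint j\cdot(u'\times B).
\]
Applying \eqref{eq:transfer} to the translates of $X'$ and using \eqref{eq:mollify}, we also get
\[
\iint(j'\times B')\cdot u^{\eps\eps}\longrightarrow-\iint j'\cdot(u\times B').
\]
By Ohm's law, the Maxwell equations contribute the integral of
\[
-j\cdot E'-j'\cdot E=-\frac2\sigma j\cdot j'+j\cdot(u'\times B')+j'\cdot(u\times B).
\]
The four triple products add up to
\[
j\cdot(u'\times\delta B)-j'\cdot(u\times\delta B)=j\cdot(\delta u\times\delta B)-\delta j\cdot(u\times\delta B).
\]
The convective terms give $\int(\delta u\cdot\nabla u)\cdot u'=\int(\delta u\cdot\nabla u)\cdot\delta u$. This proves \eqref{eq:cross}.

\emph{Step 2: the energy identity.} Weak continuity and Lemma~\ref{lem:ineq} imply that $U(\tau)$ and $U'(\tau)$ tend strongly to $U_0$ as $\tau\to0$. Taking $U'=U$ in \eqref{eq:cross} and letting $\tau\to0$ gives \eqref{eq:energy}. Thus $\norm{U(t)}_2$ is continuous, and $U\in C([0,T];L^2)$. This proves (i).

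\emph{Step 3: uniqueness.} The difference $X'-X$ is a wave with zero datum and source $\delta j$. By \eqref{eq:transfer} and $\ell\in L^2$, the integrand on the right of \eqref{eq:cross} is integrable down to $\tau=0$. Add the energy inequalities of $U$ and $U'$ and subtract \eqref{eq:cross} with $\tau=0$:
\begin{equation}\label{eq:relative}
\begin{aligned}
&\frac12\norm{\delta U(t)}_2^2+\int_0^t\Bigl(\nu\norm{\nabla\delta u}_2^2+\frac1\sigma\norm{\delta j}_2^2\Bigr)\\
&\qquad\le\int_0^t\!\!\int\Bigl(|\nabla u||\delta u|^2+|j||\delta B||\delta u|+|\delta j||u\times\delta B|\Bigr).
\end{aligned}
\end{equation}
Let $t_1\ge0$ be the largest time such that $U=U'$ on $[0,t_1]$, and suppose that $t_1<T$. For $I=[t_1,t_2]$ put
\[
Y=\norm{\delta U}_{L^\infty(I;L^2)}+\norm{\delta u}_{L^2(I;H^1)}+\norm{\delta j}_{L^2(I;L^2)}<\infty .
\]
Ladyzhenskaya's inequality gives $\norm{\delta u}_{L^4(I\times\Omega)}\lesssim Y$. By \eqref{eq:transfer},
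\[
\norm{u\times\delta B}_{L^2(I;L^2)}+\bigl\||j|\,|\delta B|\bigr\|_{L^2(I;H^{-1})}\lesssim\norm\ell_{L^2(I)}Y .
\]
Hence \eqref{eq:relative} implies
\[
Y^2\le C\bigl(\norm{\nabla u}_{L^2(I\times\Omega)}+\norm\ell_{L^2(I)}\bigr)Y^2 ,
\]
with $C$ independent of $t_2$. For $t_2$ close to $t_1$ this forces $Y=0$, contrary to the choice of $t_1$. So $U'=U$.

\emph{Step 4: continuous dependence.} Let $U_{0,n}\to U_0$. The solutions $U_n$ satisfy \eqref{eq:bounds} and \eqref{eq:mult} uniformly in $n$. The proof of Proposition~\ref{prop:exist}, now with $P^n=I$, applies to every subsequence, and each limit equals $U$ by uniqueness. Thus $X_n\to X$ in $C([0,T];\Hh)$, $(\nabla u_n,j_n)\weak(\nabla u,j)$ in $L^2_{t,x}$, and $u_n(t)\weak u(t)$ uniformly in $t$.

Consider \eqref{eq:energy} for $U_n$ at time $T$. Each term on the left is weakly lower semicontinuous, and their sum converges to the corresponding sum for $U$. So each term converges, and $(\nabla u_n,j_n)\to(\nabla u,j)$ strongly. Then \eqref{eq:energy} gives $\norm{u_n(t)}_2\to\norm{u(t)}_2$ uniformly in $t$. Since $u([0,T])$ is compact in $L^2$, we also have $\langle u_n(t),u(t)\rangle\to\norm{u(t)}_2^2$ uniformly. Therefore $u_n\to u$ in $C([0,T];L^2)$, which proves (iii).
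\end{proof}

\end{document}
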